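# Stateless Signatures From Symmetric Primitives Need Nearly Quadratically Many Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that a stateless signature scheme built from a random oracle, with black-box security $2^\lambda$ for $T\le 2^\lambda$ signatures, must make $\Omega(\lambda\log T/\log^2\lambda)$ oracle queries. This proves a conjecture of Barak and Mahmoody (FOCS 2007) up to the factor $\log^2\lambda$. For the usual notion of security, in which the number of signatures is not limited, it raises the lower bound from $\Omega(\lambda)$ to $\Omega(\lambda^2/\log^2\lambda)$. Goldreich's tree, the basis of SPHINCS+, makes $O(\lambda^2)$ queries and is therefore nearly optimal.

The bound is unconditional, places no restriction on the structure of the scheme, and extends to ideal ciphers. It applies to the cost of signing and verifying a single message, even if key generation makes $T^{1/4}$ queries. A stateful scheme needs only $O(\lambda)$ queries per message, so the gap between stateful and stateless hash-based signatures is inherent.

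## 1 Introduction

Signatures built from a hash function alone come in two kinds. In a *stateful* scheme such as XMSS [BDH11], the signer updates its memory after each signature, and restoring an old copy of that memory can destroy security. In a *stateless* scheme such as SPHINCS+ [BHK+19], standardized as SLH-DSA, the signing key never changes. Stateless schemes are safer to deploy, but much slower. They follow an idea of Goldreich [Gol86]: the signer walks down a huge virtual tree of one-time keys and regenerates a key at each level. For security $2^\lambda$, a one-time key costs about $\lambda$ hash calls. To support $T$ signatures, the tree needs depth at least $\log T$. The two costs multiply.

Barak and Mahmoody [BM07] showed that the first factor is necessary: a one-time signature scheme in the random oracle model needs $\Omega(\lambda)$ queries. They concluded with the conjecture that the product is necessary too, that is, that a $T$-time scheme with security $S$ needs $\Omega(\log T\log S)$ queries. To our knowledge, no bound that grows with $T$ has been proved for general schemes. In particular, it was possible that a stateless scheme for unboundedly many messages is as cheap as Lamport's one-time scheme [Lam79].

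In this paper we rule this out.

### 1.1 Our results

We measure security as in [BM07]. A scheme has *black-box security* $S$ if a computationally unbounded adversary that makes $Q$ queries forges with probability at most $Q/S$. The scheme is *$T$-time* if this holds for adversaries that request up to $T$ signatures (see Definition 2).

**Theorem 1.** *Let $\lambda$ be sufficiently large and let $\lambda^{36}\le T\le 2^\lambda$. Consider a stateless $T$-time signature scheme in the random oracle model, for messages of $n\ge\lambda$ bits, with black-box security $2^\lambda$. If key generation makes at most $T^{1/4}$ queries, then signing and verification together make*
$$\Omega\!\left(\frac{\lambda\log T}{\log^2\lambda}\right)$$
*queries.*

Since $T^{1/4}>\lambda^2$, the same bound holds for the total number of queries of the three algorithms, with no condition on key generation. This total is the quantity in the conjecture. For $T<\lambda^{36}$, the expression in Theorem 1 is smaller than the one-time bound of [BM07].

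Theorem 1 falls short of the conjecture by the factor $\log^2\lambda$, which we have not been able to remove. It has the following consequences and extensions.

**Standard signatures.** For $T=2^{\Omega(\lambda)}$, the optimal number of queries lies between $\Omega(\lambda^2/\log^2\lambda)$ and $O(\lambda^2)$.

**The cost of statelessness.** A stateful scheme can sign and verify with $O(\lambda)$ queries per message after $O(\lambda^2)$ queries in key generation (Section 5). For $T=2^{\Omega(\lambda)}$, removing the state therefore multiplies the cost per message by $\Omega(\lambda/\log^2\lambda)$.

**Generality.** All three algorithms may be randomized, adaptive and computationally unbounded. Keys, signatures, queries and answers may have any length. Honest signatures may be rejected with constant probability. The attack only uses signatures on uniformly random messages.

**Other oracles.** The bound also holds in the ideal cipher model, which includes a public random permutation (Theorem 3).

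As in [BM07], the result concerns schemes whose security comes from the oracle. It says nothing about schemes that use the circuit of a symmetric primitive, for example inside a zero-knowledge proof.

### 1.2 Prior work

Impagliazzo and Rudich [IR89] introduced the method of learning the likely queries of a protocol and then sampling a fake secret state. Gennaro, Gertner, Katz and Trevisan [GGKT05] proved the first efficiency bounds for signatures from one-way permutations, but their oracle is far from random. The closest work to ours is [BM07], which combines the method of [IR89] with an inequality of Bollobás [Bol65] to obtain the $\Omega(\lambda)$ bound.

Haitner, Nukrai and Yogev [HNY22] bounded the length of succinct arguments in the random oracle model. They assume a non-adaptive verifier, a strengthened security notion called salted soundness, and the randomized exponential-time hypothesis. Christ, Korten, Malkin, Mazor and Patel [CKM+26] showed that Merkle trees minimize the verifier's queries among vector commitments with deterministic verifiers. They also report a 2026 work, cited there as [CHMY26], that improves the bound of [BM07] for signatures with a non-adaptive verifier under salted soundness. We know that work only through their account. Theorem 1 needs neither restriction.

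Our proof borrows several ideas. Learning only the queries of probability $\Omega(1/q)$, for $q$-query algorithms, follows [BM09]. Finding a cheap scale among geometrically growing ones is familiar from lower bounds for data structures and memory checking [FS89, DNRV09]. Our use of a random set to separate two kinds of queries is in the spirit of the standard proof of Bollobás's inequality. Dividing an information cost among many executions by the chain rule comes from parallel repetition [Raz98].

## 2 Our techniques

This section is an informal overview. Let $q$ be the number of queries needed to sign and verify a message.

It helps to keep one insecure scheme in mind. Take Goldreich's tree, in which every node signs the public keys of its two children, but give each node a weak one-time key with only $k\ll\lambda$ secrets. A general attack must break this scheme with probability about $2^{-k}$.

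**First attempt.** The forger of [BM07] samples a fake secret state consistent with everything it has seen, and signs with it. It succeeds if the verifier avoids the queries that the signer made but never revealed. On the weak tree this fails. The path of a new message leaves the explored part of the tree at a node whose key has been certified but has never signed, and the verifier needs secrets of that node.

The correct attack replaces that node's key by a new one. With probability about $2^{-k}$, the parent's signature on the new key reveals the same secrets as its signature on the old key. So the forger must remember the parent's secrets and *forget* the public key that they certified.

**Second attempt.** Let $K$ be the set of all queries made in key generation and in the first $t$ signatures. The forger could keep a fake copy of the answers on $K$, and remember only those queries revealed by later signatures that lie in $K$. There are two difficulties. The forger cannot tell which revealed queries lie in $K$. Also, the secrets it needs may come from many different signatures, as happens when the scheme uses several trees in parallel. Waiting for one signature that reveals all of them is too expensive.

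**The actual attack.** The forger obtains three groups of signatures on random messages: $t$ *base* signatures, about $qt$ *reference* signatures and $N\approx t/q$ *probe* signatures. It remembers the verification queries of the base group. It also remembers the set $U$ of other verification queries that occur in *both* the probe group and the reference group. It forgets all other information about the signatures. It then learns the heavy queries, samples a fake copy of the answers on $K$, and signs a random message, using the real oracle outside $K$.

There are about $\log T/\log q$ geometrically spaced choices of $t$. For one of them, a typical execution has only
$$k=O(q\log q/\log T)$$
queries that are made by the reference group but not by the base group. We show that for this $t$ the attack succeeds with probability $q^{-O(k+1)}$.

**The analysis.** We construct a second copy of the whole experiment. It has the same base group and reveals the same new points of $K$. Its oracle agrees with the original one outside a sparse random set $\Delta$, which is planted to contain the hidden queries shared by the probe and reference groups. The probe executions of the copy are honest, so they are accepted. Typically they are also of the form the forger needs: their verifiers ask only those points of $K$ that the forger knows.

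It remains to show that these executions are not too unlikely from the forger's point of view. The set $U$ consists of long strings, which can reveal a great deal about the oracle. However, both the probe group and the reference group can name $U$ given a short hint. Two processes that agree on an output must obtain it from the queries they share, and those queries are known or lie in $\Delta$. A short calculation (Claim 2) makes this precise and shows that $U$ says little about the oracle elsewhere.

Altogether, the $N$ probe executions of the copy are within divergence $O(N(k+1)\log q)$ of $N$ executions that the forger could run. They rarely meet outside $K$, so one of them has divergence $O((k+1)\log q)$. This gives the success probability.

## 3 Preliminaries

### 3.1 Basic facts about information

Logarithms are base 2, and all random variables are finite. We write $H$ for Shannon entropy and $\mathrm{KL}$ for Kullback–Leibler divergence. We use the chain rule and the data processing inequality for $\mathrm{KL}$ freely.

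Suppose that $X$ determines a finite set $\Omega_X$ in which $A$ takes its values. The *deficiency* of $A$ given $X$ is
$$\mathrm{Def}(A\mid X)=\mathbb E\log\big(|\Omega_X|\cdot\Pr[A\mid X]\big)=\mathbb E\log|\Omega_X|-H(A\mid X).$$
This is the expected divergence of the conditional law of $A$ from the uniform law on $\Omega_X$. The next fact restates standard properties of entropy.

**Fact 1.**

1. $\mathrm{Def}(A,B\mid X)=\mathrm{Def}(A\mid X)+\mathrm{Def}(B\mid X,A)$.
2. $\mathrm{Def}(A\mid X)\le \mathrm{Def}(A\mid X,X')\le \mathrm{Def}(A\mid X)+H(X'\mid X)$.

**Fact 2.** *If $\mathrm{KL}(P\|P')\le d$ and $P(\mathcal G)\ge1/3$, then $P'(\mathcal G)\ge 2^{-3(d+1)}$.*

*Proof.* Data processing applied to the indicator of $\mathcal G$ gives $d\ge P(\mathcal G)\log(1/P'(\mathcal G))-1$. ∎

We also use the inequalities $u(1-u)^t\le1/t$ for $u\in[0,1]$, and $\log\frac1{1-\theta}\le2\theta$ for $\theta\in[0,1/2]$.

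### 3.2 Signature schemes in oracle models

A *random oracle* is a uniformly random function $\mathcal O:\mathcal X\to\mathcal Y$, where $\mathcal X$ and $\mathcal Y$ are arbitrary finite sets. For a partial assignment $\pi$ of answers to points, we write $\mathcal O\models\pi$ if $\mathcal O$ agrees with $\pi$. We put $\mathrm{wt}(\pi)=|\mathcal Y|^{-|\mathrm{dom}\,\pi|}$.

A deterministic oracle algorithm is a decision tree, and we identify its leaves with partial assignments. Every oracle agrees with exactly one leaf, and a random oracle agrees with the leaf $\pi$ with probability $\mathrm{wt}(\pi)$.

**Definition 1.** A *stateless signature scheme* for $n$-bit messages consists of randomized oracle algorithms $\mathsf{Gen}$, $\mathsf{Sign}(sk,m)$ and $\mathsf{Ver}(vk,m,\sigma)$, where $\mathsf{Gen}$ outputs the keys $(sk,vk)$. Its *completeness* is the probability that an honest signature on a uniformly random message is accepted, taken over the oracle and all coins. Unless stated otherwise, we require completeness at least $2/3$. It is a *$(q_0,q)$-scheme* if $\mathsf{Gen}$ makes at most $q_0$ queries, and one run of $\mathsf{Sign}$ and one run of $\mathsf{Ver}$ together make at most $q$ queries.

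**Definition 2.** An adversary receives $vk$, queries the oracle and requests signatures. It *forges* if it outputs an accepted signature on a message that it did not request. The scheme is *$T$-time with black-box security $S$* if the following holds for every $Q\ge1$. Every adversary that makes at most $Q$ oracle queries and requests in total, of which at most $T$ are requests, forges with probability at most $Q/S$.

Charging the adversary for its requests only weakens the security notion, and so strengthens the lower bound.

Fix the keys and the oracle. An *execution* signs a message and verifies the result. It is determined by its *seed* $\rho$, which consists of the message, the coins of $\mathsf{Sign}$ and the coins of $\mathsf{Ver}$. Seeds are always chosen uniformly. The *transcript* of an execution is its seed together with its queries and their answers. We write $S$ for the set of all its queries and $V\subseteq S$ for the set of the verifier's queries.

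## 4 Proof of the main result

**Theorem 2.** *Let $q\ge2$, $q_0\ge1$ and $r\ge1$ be integers, and put $T_r=40\,q\,q_0\,(41q)^r$. Consider a stateless $(q_0,q)$-scheme for $n$-bit messages in the random oracle model, with completeness at least $1/2$. There is an adversary that requests signatures on at most $T_r$ random messages, makes at most $63q^2T_r$ queries and requests in total, and forges with probability at least*
$$2^{-168\,(q/r)\log(9q)-46}-T_r2^{-n}.$$

*Proof of Theorem 1 from Theorem 2.* We may assume $2\le q\le\lambda^2$, so that $41q\le\lambda^3$. Put
$$r=\left\lfloor\frac{\log T}{12\log\lambda}\right\rfloor-1\ \ge\ \frac{\log T}{36\log\lambda}\ \ge\ 1.$$
Then $T_r\le q_0(41q)^{r+1}\le T^{1/2}\le2^{\lambda/2}$. Security and the assumption $n\ge\lambda$ give
$$2^{-168(q/r)\log(9q)-46}\le 64q^2T_r2^{-\lambda}\le64\lambda^42^{-\lambda/2}.$$
For large $\lambda$ it follows that $504\,(q/r)\log\lambda\ge\lambda/4$. Hence $q\ge10^{-5}\lambda\log T/\log^2\lambda$. ∎

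The rest of this section proves Theorem 2.

**Choosing the scale.** Consider key generation, with query set $G$, followed by executions $0,1,2,\dots$ with independent seeds. For $t\ge0$ let
$$f(t)=\mathbb E\,\big|S_0\cap(G\cup S_1\cup\dots\cup S_t)\big|+\mathbb E\,\big|V_0\cap(V_1\cup\dots\cup V_t)\big|.$$
Both terms are nondecreasing in $t$ and lie in $[0,q]$. Let $t_j=20\,q\,q_0(41q)^j$. There is a $j<r$ with $f(t_{j+1})-f(t_j)\le2q/r$. We fix this $j$ and set
$$t=t_j,\qquad t'=41qt,\qquad N=\frac t{20q},\qquad k=\frac{2q}r,\qquad M=246\,tq^3,$$
$$\theta=\frac NM=\frac1{4920q^4},\qquad c=k\log\frac1\theta+2.$$

**The real experiment.** Choose $\mathcal O$, generate keys, and run three groups of executions with independent seeds: $t$ *base* executions, $t'-t$ *reference* executions and $N$ *probe* executions. There are $t'+N\le T_r$ executions in all. We write $S_{\rm base},S_{\rm ref},S_{\rm prb}$ and $V_{\rm base},V_{\rm ref},V_{\rm prb}$ for the unions of the query sets in each group. Define
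$$K=G\cup S_{\rm base},\qquad A=K\cup S_{\rm ref}\cup S_{\rm prb},\qquad U=(V_{\rm prb}\cap V_{\rm ref})\setminus V_{\rm base}.$$
We always have $|K|\le2tq$ and $|A|\le2t'q=82tq^2\le M$. The choice of scale, applied to each probe execution, gives
$$\mathbb E\,|U|\le Nk,\qquad \mathbb E\,\big|(S_{\rm prb}\cap S_{\rm ref})\setminus K\big|\le Nk.\tag{1}$$

Let $W$ consist of the coins of $\mathsf{Gen}$, the base seeds and $\mathcal O|_K$. It determines $sk$, $vk$, $K$ and $V_{\rm base}$. Given $W$, the other seeds and the answers outside $K$ are uniform and independent.

The *digest* is $D=(vk,V_{\rm base},U)$. On a digest $d$, the *learner* first queries every point of the two sets in $d$. Then, as long as some unqueried point $x$ satisfies
$$\Pr\big[x\in A\ \big|\ D=d,\ \mathcal O\text{ agrees with the answers so far}\big]>\frac1{2q},$$
it queries the first such point. It stops if the conditioning event has probability zero. For each fixed $d$, the learner is a deterministic decision tree.

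Let $L$ be the set of points that the learner queries on the true digest. Put
$$Y=(D,\mathcal O|_L),\qquad X=(W,Y).$$

**The adversary's algorithm.**

- **Step 1: Request signatures.** Request signatures on $t'+N$ independent random messages, and verify each with fresh coins. Compute $D$ and discard everything else.
- **Step 2: Learn.** Run the learner on $D$ to obtain $Y$. Abort if it needs more than $20M$ queries.
- **Step 3: Sample.** Sample $\widetilde W$ from the law of $W$ given $Y$. Let $\widetilde{sk}$ and $\widetilde K$ be its signing key and query set.
- **Step 4: Forge.** Sign a fresh random message with $\widetilde{sk}$. Answer the queries in $\widetilde K$ according to $\widetilde W$, and all others by $\mathcal O$. Output the message and the signature.

Since $20M=120\,t'q^2\le60\,T_rq^2$, the adversary makes at most $63q^2T_r$ queries and requests.

**Analysis.** We first record what the learner achieves.

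**Lemma 1.**

1. $\mathbb E\,|A\cup L|\le M$.
2. *Fix a possible value of $Y$. If $\tau$ is a partial assignment to at most $q$ points outside $L$, then $\Pr[\mathcal O\models\tau\mid Y]\ge\mathrm{wt}(\tau)/2$.*

*Proof.* The queries of the learner's first phase lie in $A$. Each later query is a new point that lies in $A$ with conditional probability more than $1/(2q)$. The expected number of later queries is therefore at most $2q\,\mathbb E|A|$. Hence $\mathbb E|A\cup L|\le(1+2q)\cdot82tq^2\le M$.

For the second part, each point outside $L$ lies in $A$ with probability at most $1/(2q)$ given $Y$. So $\mathrm{dom}\,\tau$ misses $A$ with probability at least $1/2$. Now condition also on all coins and seeds, and on $\mathcal O|_A$. These determine $D$, and the only remaining condition on $\mathcal O$ is that it agrees with a fixed assignment on $A\cup L$. All other answers are thus uniform. ∎

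Next we define an *ideal experiment*. Sample $X$ as in the real experiment. Let $\mathcal O_X$ be an oracle that agrees with $\mathcal O$ on $K\cup L$ and is freshly random elsewhere. Run one execution with a fresh seed, the keys given by $W$, and the oracle $\mathcal O_X$. The execution *wins* if

- it is accepted,
- its verifier's queries satisfy $V\cap K\subseteq L$, and
- $|L|\le20M$.

Let $p$ be the probability of winning.

**Lemma 2.** *The adversary forges with probability at least $p/2-T_r2^{-n}$.*

*Proof.* The pair $(\widetilde W,Y)$ has the same law as $X$, and $\widetilde W$ is independent of $\mathcal O$ given $Y$. Fix $Y$ with $|L|\le 20M$, and fix $\widetilde W$. Fix also a seed $\rho$, made up of the message and signing coins of Step 4 and the coins with which the forgery is finally verified.

Consider a winning transcript of the ideal experiment for these values. Let $\tau$ be its restriction to the points outside $\widetilde K\cup L$. In the ideal experiment this transcript has conditional probability $\mathrm{wt}(\tau)$.

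Suppose that $\mathcal O\models\tau$. Then the signer in Step 4 follows this transcript. The final verifier uses only the real oracle, but it also follows the transcript: its queries in $\widetilde K$ lie in $L$, where $\widetilde W$ agrees with $\mathcal O$. So the signature is accepted.

Different transcripts give disjoint events $\mathcal O\models\tau$. Summing over them with Lemma 1 and averaging, the output is accepted with probability at least $p/2$. The output message is independent of the requested messages, so it equals one of them with probability at most $T_r2^{-n}$. ∎

The main step is the following lemma.

**Lemma 3.** $p\ge2^{-21c-3}$.

Since $\log(1/\theta)\le4\log(9q)$, we have $21c+4\le168(q/r)\log(9q)+46$. Lemmas 2 and 3 therefore imply Theorem 2.

### 4.1 Proof of Lemma 3

Let $\omega$ denote all the randomness of the real experiment: the coins of $\mathsf{Gen}$, the seeds and the oracle. The learner is never aborted in this subsection. Let
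$$J=(S_{\rm prb}\cap S_{\rm ref})\setminus(K\cup L)$$
be the set of hidden queries shared by the probe and reference groups.

**Planting a random set.** Given $\omega$, let $\Delta$ consist of $J$ together with each point outside $A\cup L$ independently with probability $\theta$. Then
$$\Delta\cap(A\cup L)=J.\tag{2}$$
Whenever (2) holds, we have
$$\Delta\cap(K\cup L)=\emptyset\qquad\text{and}\qquad S_{\rm prb}\cap S_{\rm ref}\subseteq K\cup L\cup\Delta.\tag{3}$$

Let $P$ be the law of $(\omega,\Delta)$. Expectations are under $P$ unless stated otherwise. We compare $P$ with the law $\mu$ in which $\omega$ has the same distribution, but $\Delta$ contains each point of $\mathcal X\setminus K$ independently with probability $\theta$. Under $\mu$, the set $\Delta$ is independent of $\omega$ given $W$. We have
$$P(\omega,\Delta)=w(\omega)\cdot\mathbf 1[(2)\text{ holds}]\cdot\mu(\omega,\Delta),$$
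where
$$w(\omega)=\theta^{-|J|}(1-\theta)^{-|(A\cup L)\setminus(K\cup J)|}\ge1.$$
By (1) and Lemma 1,
$$\mathrm{KL}(P\|\mu)=\mathbb E\log w\le Nk\log\tfrac1\theta+2\theta M=Nc.\tag{4}$$

**The second copy.** Put
$$Z=\mathcal X\setminus(K\cup\Delta),\qquad R=U\cap K,\qquad C=(W,\Delta,\mathcal O|_Z,R).$$
Sample $\omega'$ from the law of $\omega$ given $C$, independently of $\omega$ given $C$. Primes denote the objects defined by $\omega'$.

By construction, $\omega'$ is distributed as a real experiment, $W'=W$ and $R'=R$. Its oracle $\mathcal O'$ agrees with $\mathcal O$ outside $\Delta$. By (3), it therefore agrees with $\mathcal O$ on $K\cup L$.

Let $\rho'_{\rm prb}$ be the tuple of probe seeds of $\omega'$, and let $E_1,\dots,E_N$ be its probe transcripts. We use three claims, which are proved in Section 4.2.

**Claim 1.** $\mathrm{Def}\big(\rho'_{\rm prb},\mathcal O'|_\Delta\ \big|\ C\big)\le2Nc$.

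**Claim 2.** $\mathrm{Def}\big(\mathcal O|_{Z\setminus L}\ \big|\ X,\Delta\big)\le5Nc$.

**Claim 3.** *For every $i\le N$, with probability at least $1/3$ all of the following hold:*

- *(a) $E_i$ is accepted.*
- *(b) Every query of $E_i$ that also appears in $E_1,\dots,E_{i-1}$ lies in $K$.*
- *(c) Every verifier query of $E_i$ that lies in $K$ lies in $L$.*
- *(d) $|L|\le20M$.*

**Combining the claims.** The set $\mathcal X\setminus(K\cup L)$ is the disjoint union of $Z\setminus L$ and $\Delta$, and $\mathcal O'=\mathcal O$ on $Z$. By Fact 1,
$$\mathrm{Def}\big(\rho'_{\rm prb},\mathcal O'|_{\mathcal X\setminus(K\cup L)}\ \big|\ X\big)\le\mathrm{Def}\big(\mathcal O|_{Z\setminus L}\ \big|\ X,\Delta\big)+\mathrm{Def}\big(\rho'_{\rm prb},\mathcal O'|_\Delta\ \big|\ X,\Delta,\mathcal O|_{Z\setminus L}\big).$$
The condition in the last term is a function of $(\omega,\Delta)$, and it determines $C$. Given $C$, the copy $\omega'$ is independent of $(\omega,\Delta)$. So the last term equals the deficiency in Claim 1, and the sum is at most $7Nc$.

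Let $F_1,\dots,F_N$ be the transcripts of $N$ executions with fresh seeds, all run with one oracle $\mathcal O_X$. The $E_i$ are obtained from $X$, their seeds and their oracle's answers outside $K\cup L$ by the same function as the $F_i$ are. For the $F_i$, those seeds and answers are uniform given $X$. By data processing,
$$\mathrm{KL}\big((X,E_1,\dots,E_N)\,\big\|\,(X,F_1,\dots,F_N)\big)\le7Nc.$$
By the chain rule, there is an $i$ such that
$$\mathrm{KL}\big((X,E_{<i},E_i)\,\big\|\,(X,E_{<i},F)\big)\le7c.$$
Here $F$ is the transcript of an execution with a fresh seed. Its oracle agrees with $\mathcal O$ on $K\cup L$, agrees with $E_{<i}$ on their queries, and is freshly random elsewhere.

By Claim 3 and Fact 2, conditions (a)–(d) hold with $F$ in place of $E_i$ with probability at least $2^{-3(7c+1)}$. A transcript that satisfies (b) meets $E_{<i}$ only in $K$. Its probability as a value of $F$, given $(X,E_{<i})$, thus equals its probability in the ideal experiment given $X$. Conditions (a), (c) and (d) say that it wins. Hence $p\ge2^{-21c-3}$. ∎

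### 4.2 Proofs of Claims 1 to 3

*Proof of Claim 1.* The pairs $(\omega',C)$ and $(\omega,C)$ have the same law, so we may drop the primes. Let $C_0=(W,\Delta,\mathcal O|_Z)$. Under $\mu$, the pair $(\rho_{\rm prb},\mathcal O|_\Delta)$ is uniform given $C_0$. The chain rule, data processing and (4) give
$$\mathrm{Def}(\rho_{\rm prb},\mathcal O|_\Delta\mid C_0)\le\mathrm{KL}(P\|\mu)\le Nc.$$

The set $R$ is a subset of $K$, and $\mathbb E|R|\le Nk$ by (1). Compare its law with that of a set containing each point of $K$ independently with probability $\theta$. Nonnegativity of divergence gives
$$H(R\mid C_0)\le H(R\mid W)\le\mathbb E\left[|R|\log\tfrac1\theta+|K|\log\tfrac1{1-\theta}\right]\le Nc.$$
Since $C=(C_0,R)$, the claim follows from Fact 1. ∎

*Proof of Claim 2.* By Fact 1, it suffices to bound
$$\delta=\mathrm{Def}\big(\mathcal O|_{Z\setminus L}\ \big|\ X,\Delta,\mathcal O|_\Delta\big).$$

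For fixed values of $W$, $\Delta$ and $U$, consider the following decision tree on $\mathcal X\setminus K$. It queries all of $\Delta$, and then runs the learner on $(vk,V_{\rm base},U)$, taking the answers in $K$ from $W$. For the true values, let $\pi$ be the leaf that $\mathcal O$ reaches. Then $\pi=\mathcal O|_{(\Delta\cup L)\setminus K}$, and the tuples $(X,\Delta,\mathcal O|_\Delta)$ and $(W,\Delta,U,\pi)$ determine each other.

For fixed values $W,\Delta,U$ and a leaf $\pi$ of their tree, define three probabilities over $\omega$:
$$\begin{aligned}
s&=\Pr\big[\,U(\omega)=U\text{ and (2) holds for }(\omega,\Delta)\ \big|\ W,\ \mathcal O\models\pi\,\big],\\
s_{\rm prb}&=\Pr\big[\,U\subseteq V_{\rm prb}\ \big|\ W,\ \mathcal O\models\pi\,\big],\\
s_{\rm ref}&=\Pr\big[\,U\subseteq V_{\rm ref}\ \big|\ W,\ \mathcal O\models\pi\,\big].
\end{aligned}$$
Under $\mu$ and given $W$, the probability that $(\Delta,U,\pi)$ takes these values and (2) holds is exactly
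$$\mu(\Delta\mid W)\cdot\mathrm{wt}(\pi)\cdot s.\tag{5}$$
Inside expectations, $s$ is evaluated at the true values. It is then positive with probability one.

*Step 1: $\delta\le Nc+\mathbb E\log(1/s)$.*

Write $o=\mathcal O|_{\mathcal X\setminus K}$. There are $\mathrm{wt}(\pi)/\mathrm{wt}(o)$ ways to complete $\pi$ to an assignment on $\mathcal X\setminus K$, so
$$\delta=\mathbb E\log\frac{P(o\mid W,\Delta,U,\pi)\,\mathrm{wt}(\pi)}{\mathrm{wt}(o)}.$$
Because $w\ge1$, the probability $P(\Delta,U,\pi\mid W)$ is at least the quantity (5). Therefore
$$P(o\mid W,\Delta,U,\pi)\le\frac{P(o,\Delta\mid W)}{\mu(\Delta\mid W)\,\mathrm{wt}(\pi)\,s}.$$
We also have $\mu(o,\Delta\mid W)=\mathrm{wt}(o)\,\mu(\Delta\mid W)$. Substituting,
$$\delta\le\mathbb E\log\frac{P(o,\Delta\mid W)}{\mu(o,\Delta\mid W)}+\mathbb E\log\frac1s.$$
The first term is at most $\mathrm{KL}(P\|\mu)\le Nc$.

*Step 2: $s\le s_{\rm prb}\,s_{\rm ref}$.*

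On the event that defines $s$, both $U\subseteq V_{\rm prb}$ and $U\subseteq V_{\rm ref}$ hold. By (3), the two groups also have no common query outside $K\cup\mathrm{dom}\,\pi$.

Fix the seeds. Each group is then a decision tree on the points outside $K\cup\mathrm{dom}\,\pi$, where the oracle is uniform. A pair of leaves $\tau,\tau'$ with disjoint domains is reached with probability $\mathrm{wt}(\tau)\,\mathrm{wt}(\tau')$. Sum this over all pairs that satisfy the two inclusions, and drop the requirement of disjointness. The sum factors as a product. The seeds of the two groups are independent, so averaging over them gives the inequality.

*Step 3: $\mathbb E\log(1/s)\le4Nc$.*

For fixed $W,\Delta,U$, the leaves $\pi$ partition the oracles. Hence
$$\sum_\pi\mathrm{wt}(\pi)\,s_{\rm prb}=\Pr[U\subseteq V_{\rm prb}\mid W].$$
Multiply by $\theta^{|U|}$ and sum over all sets $U$:
$$\sum_U\theta^{|U|}\sum_\pi\mathrm{wt}(\pi)\,s_{\rm prb}=\mathbb E\big[(1+\theta)^{|V_{\rm prb}|}\ \big|\ W\big]\le e^{\theta M}=e^N.$$
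The same bound holds for $s_{\rm ref}$. By Step 2, $\sqrt s\le(s_{\rm prb}+s_{\rm ref})/2$. Using (5), we obtain
$$\mathbb E\left[\frac{\theta^{|U|}}{w\sqrt s}\right]=\mathbb E_W\sum_\Delta\mu(\Delta\mid W)\sum_U\theta^{|U|}\sum_\pi\mathrm{wt}(\pi)\sqrt s\ \le\ e^N.$$
Jensen's inequality, (1) and (4) now give
$$\tfrac12\,\mathbb E\log\tfrac1s\ \le\ \mathbb E\log w+\mathbb E|U|\log\tfrac1\theta+N\log e\ \le\ 2Nc.$$

Steps 1 and 3 together give $\delta\le5Nc$. ∎

*Proof of Claim 3.* Recall that $\omega'$ is distributed as a real experiment. So (a) holds with probability at least $1/2$. We show that each of the other conditions fails with probability at most $1/20$.

For (b), fix the keys and the oracle $\mathcal O'$. Let $u_x$ be the probability that an execution queries $x$. For $h<i$, the point $x$ appears in both $E_h$ and $E_i$, but in no base execution, with probability $u_x^2(1-u_x)^t\le u_x/t$. Since $\sum_xu_x\le q$, condition (b) fails with probability at most $Nq/t=1/20$.

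For (c), let $x\in K$ be a verifier query of $E_i$. If $x\in V_{\rm base}$, then $x\in L$. If $x\in V'_{\rm ref}\setminus V_{\rm base}$, then
$$x\in U'\cap K=R'=R\subseteq U\subseteq L.$$
So (c) can fail only if some such $x$ is missing from $V'_{\rm ref}$. Fix $W$ and $\mathcal O'$, and let $v_x$ be the probability that the verifier of an execution queries $x$. The failure probability is at most
$$\sum_{x\in K}v_x(1-v_x)^{t'-t}\le\frac{|K|}{t'-t}\le\frac{2tq}{40qt}=\frac1{20}.$$

Condition (d) fails with probability at most $1/20$, by Lemma 1 and Markov's inequality. All four conditions therefore hold with probability at least $1/2-3/20>1/3$. ∎

## 5 Known schemes for comparison

The two constructions below are standard, and we recall them only to count their queries. Both use Lamport keys that sign $O(\lambda)$-bit hashes, so generating or using a key costs $O(\lambda)$ queries. With suitable constants, both have security $2^\lambda$ for up to $2^\lambda$ signatures.

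**Without state** [Gol86]. Place a one-time key at every node of a binary tree of depth $O(\lambda)$. Derive each key from a master secret through the oracle. The key at an inner node signs the public keys of its children. A message is signed at a pseudorandom leaf, and the signature includes the certificates along the path to that leaf.

Key generation makes $O(\lambda)$ queries. Signing and verification make $O(\lambda^2)$ queries. For $T=2^{\Omega(\lambda)}$, Theorem 1 is thus tight up to a factor $O(\log^2\lambda)$.

**With state** [Mer89, MMM02]. Key generation creates $\lambda+1$ one-time keys and the first tree below. For $0\le j\le\lambda$, the $j$-th key certifies the root of a Merkle tree with $2^j$ one-time keys at its leaves. This tree is used for the next $2^j$ messages. With each of these messages, the signer also builds and stores two leaves of the next tree, together with the inner nodes that they complete.

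Key generation makes $O(\lambda^2)$ queries. A signature consists of two one-time signatures and a path of length at most $\lambda$. Signing and verification make $O(\lambda)$ queries. So Theorem 1 is false for stateful schemes. Our proof uses statelessness when it treats all executions as independent and identically distributed given the keys and the oracle.

## 6 Extension to ideal ciphers

An *ideal cipher* with block length $b$ consists of an independent random permutation of $\{0,1\}^b$ for each key in a finite set. It can be queried in both directions. A public random permutation is the case of a single key.

We use the following form of a theorem of Coron, Holenstein, Künzler, Patarin, Seurin and Tessaro [CHK+16]. For even $b$, the 14-round keyed Feistel network over a random oracle is indifferentiable from an ideal cipher. More precisely, there are an absolute constant $\kappa\ge1$ and a simulator with the following property. Against any distinguisher that makes $Q$ queries, the simulator makes at most $(2Q)^\kappa$ queries to the cipher, and the distinguishing advantage is at most $(2Q)^\kappa2^{-b/2}$.

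**Theorem 3.** *There is a constant $\gamma>0$ such that the following holds for sufficiently large $\lambda$ and all $\lambda^{1/\gamma}\le T\le2^\lambda$. Consider a stateless $(q_0,q)$-scheme for messages of $n\ge\lambda$ bits that uses an ideal cipher of even block length. If it is $T$-time with black-box security $2^\lambda$ and $q_0\le T^\gamma$, then $q=\Omega(\lambda\log T/\log^2\lambda)$.*

*Proof.* Assume $2\le q\le\lambda^2$, and put $r=\lfloor\log T/(48\kappa\log\lambda)\rfloor$. If $\gamma$ is small enough, then $r\ge1$. We will apply Theorem 2 with the parameters $14q_0$, $14q$ and $r$.

The whole forgery experiment, including the honest algorithms, then makes at most $Q=\lambda^{O(1)}q_0\lambda^{3r}$ queries and requests. For small enough $\gamma$ we have $(2Q)^\kappa\le T^{1/8}\le2^{\lambda/8}$. The attack succeeds with probability at least $\varepsilon-2^{-7\lambda/8}$, where
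$$\varepsilon=2^{-168(14q/r)\log(126q)-46}.$$

Suppose first that $b\le\lambda/2$. View the cipher as a random oracle that maps each key to the full table of its permutation. One oracle query answers a cipher query, and $2^b$ cipher queries answer an oracle query. The attack thus gives an adversary against the original scheme with at most $2^{5\lambda/8}$ queries and requests.

Suppose now that $b>\lambda/2$. Replace the cipher by the Feistel network. The result is a $(14q_0,14q)$-scheme in the random oracle model, with completeness at least $2/3-2^{-\lambda/8}\ge1/2$. Run the attack on this scheme, and let the simulator answer the attack's oracle queries. This gives an adversary against the original scheme with at most $2^{1+\lambda/8}$ queries and requests. Its success probability is smaller by at most $2^{\lambda/8}2^{-\lambda/4}=2^{-\lambda/8}$.

In both cases, security implies $\varepsilon\le2^{1-\lambda/8}$. Hence $q=\Omega(\lambda r/\log\lambda)=\Omega(\lambda\log T/\log^2\lambda)$. ∎

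## 7 Conclusions and open questions

Up to logarithmic factors, a stateless signature scheme must pay for one full one-time key each time the number of signatures doubles. Several questions remain.

- Can the factor $\log^2\lambda$ be removed? One logarithm comes from spacing the scales by a factor of about $q$. The other is the cost $\log(1/\theta)$ of each planted query.

- Our adversary makes few queries and succeeds with small probability, which is enough to violate Definition 2. Is there an adversary that makes $\mathrm{poly}(T)\cdot2^{O(q\log^2q/\log T)}$ queries and succeeds with probability close to one, like the one-time adversary of [BM07]?

- Theorem 1 counts signing and verification together. If the signer may make $\mathrm{poly}(\lambda)$ queries, must the verifier alone make $\Omega(\lambda\log T/\log^2\lambda)$ queries?

- Is there a corresponding bound on signature length? For $T=2^\lambda$, trees of Winternitz keys give signatures of about $\lambda^3/\log^2\lambda$ bits. Our method gives no lower bound on length.
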